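\documentclass[10pt]{llncs}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Pcsp}{PCSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\nm}{name}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dlg}{\;{:}{-}\;}
\newcommand{\false}{\mathit{false}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Datalog with Infinite Templates:\\ Width Collapse and Decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Bodirsky and Dalmau described, for given $l$ and $k$, when the constraint
satisfaction problem (CSP) of an $\omega$-categorical template is solved by a
Datalog program of width $(l,k)$. Their theorem does not say which $l$ and $k$
to try, or how to find out whether any will work. We settle both questions for
all first-order reducts of finitely bounded homogeneous structures. If the
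homogeneous structure has relations of arity at most $r\geq 2$ and bounds of
size at most $b$, then every reduct whose CSP is in Datalog has relational
width $(2r,\max(3r,b))$. This is optimal, and was known only under additional
assumptions. We also show that it is decidable whether the CSP of a given
reduct is in Datalog. Both results come from a characterization that applies to
all $\omega$-categorical templates, and to promise problems. In particular,
every finite promise CSP of bounded width has relational width $(2,3)$, and
bounded width is decidable for finite promise CSPs.
\end{abstract}

\section{Introduction}

A structure $\Gamma$ with a finite relational signature $\tau$, called a
\emph{template}, determines the following computational problem.

\medskip\noindent
{\bf CSP($\Gamma$)}\\
INSTANCE: A finite structure $A$ with signature $\tau$.\\
QUESTION: Does $A$ map homomorphically to $\Gamma$?
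\medskip

Many problems, for instance in qualitative reasoning about time and space, need
an infinite template. Often this template can be chosen to be
\emph{$\omega$-categorical}, and in the standard examples it is even a
\emph{first-order reduct of a finitely bounded homogeneous structure}.
Templates of the latter kind have finite descriptions, and they form the scope
of the dichotomy conjecture of Bodirsky and Pinsker. They include the finite
structures and the structures definable in $(\mathbb Q;<)$ or in the random
graph. Definitions are given in Section~\ref{sect:defs}.

\paragraph{Datalog.}
Algorithms that propagate local information can be written as Datalog programs.
A program has \emph{width $(l,k)$} if it derives facts of arity at most $l$ by
rules with at most $k$ variables. In the following example, $X$ is an input
relation of arity $2r$, and $\bar x,\bar y,\bar z$ are $r$-tuples of variables.
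\begin{align*}
\mathit{odd}(\bar x,\bar y)&\dlg X(\bar x,\bar y) &
\mathit{even}(\bar x,\bar z)&\dlg \mathit{odd}(\bar x,\bar y),\mathit{odd}(\bar y,\bar z)\\
\mathit{odd}(\bar x,\bar y)&\dlg X(\bar y,\bar x) &
\mathit{odd}(\bar x,\bar z)&\dlg \mathit{even}(\bar x,\bar y),\mathit{odd}(\bar y,\bar z)\\
\false&\dlg \mathit{odd}(\bar x,\bar x)
\end{align*}
The program has width $(2r,3r)$ and searches for an odd cycle in a graph whose
vertices are $r$-tuples.

Extending work of Feder and Vardi~\cite{FV}, Bodirsky and Dalmau~\cite{BD}
proved that for $\omega$-categorical $\Gamma$ the following are equivalent:
\begin{itemize}
\item some program of width $(l,k)$ solves $\Csp(\Gamma)$;
\item the \emph{canonical} program of width $(l,k)$ solves $\Csp(\Gamma)$;
\item the existential $(l,k)$-pebble game decides $\Csp(\Gamma)$;
\item $\Csp(\Gamma)$ has an obstruction set of treewidth at most $(l,k)$.
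\end{itemize}
All of these conditions refer to the same pair $(l,k)$, and all quantify over
infinitely many instances. The theorem therefore gives neither a bound on the
width nor a test for solvability by Datalog, and the problem of finding an
effective characterization is left open in~\cite{BD}. For finite templates a
bound and a test follow from deep results in universal
algebra~\cite{BK,Barto}. For infinite templates they have been obtained for
particular classes, which we review in Section~\ref{sect:art}.

\paragraph{Results.}
Let $B$ be a homogeneous structure with relations of arity at most $r\geq2$ and
with bounds of size at most $b$. Let $\Gamma$ be a first-order reduct of $B$
with relations of arity at most $a$. We prove that the following are equivalent:
\begin{itemize}
\item some Datalog program, \emph{of any width}, solves $\Csp(\Gamma)$;
\item the canonical program of width $(2r,\max(3r,b,a))$ solves $\Csp(\Gamma)$;
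\item $\Gamma$ has relational width $(2r,\max(3r,b))$;
\item one finite system of constraints over finite domains, computable from the
description of $\Gamma$, has a solution.
\end{itemize}
So the width hierarchy collapses, and solvability by Datalog is decidable. None
of the numbers $2r$, $3r$ and $b$ can be lowered. We assume nothing about the
polymorphisms of $\Gamma$, and we need neither that $\Gamma$ is a core nor that
$B$ has a Ramsey expansion.

The main theorem (Theorem~\ref{thm:main}) is more general in two respects.
First, it only requires a property that we call \emph{locality}. Every
$\omega$-categorical template whose CSP is in Datalog is local, so we obtain a
characterization for all the templates considered in~\cite{BD}. Second, it
holds for promise problems, where to our knowledge the collapse and the
decidability are new even over finite domains. The applications are collected
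in Section~\ref{sect:appl}.

The proof uses no universal algebra. In Section~\ref{sect:networks} we consider
a weak form of consistency, cycle consistency, and show that its power is
determined by one finite test network. The central step is
Section~\ref{sect:amplify}. There we turn a cycle-consistent network into an
instance on which Duplicator wins with any prescribed number of pebbles, and
whose solutions still solve the original network up to automorphisms.

\section{Definitions and basic facts}\label{sect:defs}

\subsection{Structures and orbits}
Throughout, $\tau$ is a finite relational signature with arities between $1$
and $a$. Structures are non-empty and at most countable. We write $D_\Gamma$
for the domain of $\Gamma$, and $A\to\Gamma$ if there is a homomorphism from $A$
to $\Gamma$. An $n$-tuple is a map with domain $[n]=\{1,\dots,n\}$. Thus an
$n$-tuple $t$ and a map $\iota\colon[r]\to[n]$ give an $r$-tuple $t\circ\iota$.

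A permutation group is \emph{oligomorphic} if it has finitely many orbits of
$n$-tuples for each $n$. A structure is \emph{$\omega$-categorical} if its
automorphism group is oligomorphic; this includes the finite structures.

Let $B$ have a finite relational signature. It is \emph{homogeneous} if tuples
that satisfy the same atomic formulas lie in the same orbit of $\Aut(B)$. It is
\emph{finitely bounded} if there is a finite set of finite structures, the
\emph{bounds}, such that a finite structure embeds into $B$ exactly when no
bound embeds into it. A \emph{first-order reduct} of a homogeneous $B$ is a
structure on $D_B$ whose relations are first-order definable in $B$, or
equivalently quantifier-free definable. It is $\omega$-categorical.

\subsection{Datalog}
A \emph{Datalog program} is a finite set of rules
$\psi\dlg\phi_1,\dots,\phi_n$ built from atomic formulas. The head $\psi$ uses
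an auxiliary symbol, and the body may use auxiliary symbols and symbols from
$\tau$. On a finite $\tau$-structure, the rules are applied until no new fact
can be derived. One of the auxiliary symbols is the nullary symbol $\false$. If
a program derives $\false$ on $A$, and $A\to A'$, then it derives $\false$ on
$A'$. A program is \emph{sound} for $\Gamma$ if it derives $\false$ on no $A$
with $A\to\Gamma$.

Let $\Gamma\to\Delta$. The promise problem $\Pcsp(\Gamma,\Delta)$ is to
distinguish the finite $A$ with $A\to\Gamma$ from those with $A\not\to\Delta$.
A program \emph{solves} it if the program is sound for $\Gamma$ and derives
$\false$ whenever $A\not\to\Delta$. If there is such a program, the problem is
\emph{in Datalog}, or has \emph{bounded width}. The problem $\Csp(\Gamma)$ is
$\Pcsp(\Gamma,\Gamma)$, and a reader interested only in CSPs may take
$\Delta=\Gamma$ everywhere.

\subsection{The pebble game, treewidth, and relational width}
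A \emph{winning strategy for Duplicator} in the existential $(l,k)$-pebble game
on $A$ and $\Gamma$ is a non-empty set of partial homomorphisms from $A$ to
$\Gamma$ that is closed under restrictions and has the following property: a
member with at most $l$ elements in its domain extends, within the set, to
every larger domain with at most $k$ elements.

A structure has \emph{treewidth at most $(l,k)$} if it has a tree-decomposition
in which bags have at most $k$ elements and distinct bags share at most $l$.

An \emph{$(l,k)$-system} for $A$ over $\Gamma$ consists of the following
non-empty \emph{lists}:
\begin{itemize}
\item for each set $X$ of at most $k$ elements of $A$, a set $\cL_X$ of maps
$X\to D_\Gamma$;
\item for each $R\in\tau$ and $\bar a\in R^A$, a set $\cL_{R(\bar a)}$ of maps
$h$ from the entries of $\bar a$ to $D_\Gamma$ with $h\circ\bar a\in R^\Gamma$.
\end{itemize}
Any two lists must have the same restriction to each common subset of their
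domains with at most $l$ elements. The $(l,k)$-minimality algorithm accepts $A$
exactly if such a system exists. The pair $(\Gamma,\Delta)$ has
\emph{relational width $(l,k)$} if every finite $A$ with an $(l,k)$-system over
$\Gamma$ maps to $\Delta$. For $\Delta=\Gamma$ we speak of the relational width
of $\Gamma$.

\subsection{Local templates}
Let $1\leq r\leq m$. We add to $\tau$ an $m$-ary symbol $\top$, which denotes
the full relation in every structure. A \emph{fact} of $A$ is an expression
$R(\bar a)$ with $R\in\tau\cup\{\top\}$ and $\bar a\in R^A$.

\begin{definition}
Let $G_\Delta\leq\Aut(\Delta)$ be oligomorphic. An \emph{orbit assignment} for
$A$ chooses a $G_\Delta$-orbit $O_{\bar u}$ of $r$-tuples for every
$\bar u\in D_A^r$, so that the following holds: for each fact $R(\bar a)$ of
$A$, of arity $n$, there is $t\in R^\Delta$ with
$t\circ\iota\in O_{\bar a\circ\iota}$ for all $\iota\colon[r]\to[n]$.

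We call $\Delta$ \emph{$(r,m)$-local} for $G_\Delta$ if every finite $A$ with
an orbit assignment maps to $\Delta$.
\end{definition}

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item A finite structure is $(1,1)$-local for the trivial group.
\item Let $B$ be homogeneous, with relations of arity at most $r\geq2$ and
bounds of size at most $b$. Then every first-order reduct $\Delta$ of $B$ is
$(r,\max(r+1,b))$-local for $\Aut(B)$.
\item If $\Csp(\Delta)$ is in Datalog and $G_\Delta\leq\Aut(\Delta)$ is
oligomorphic, then $\Delta$ is $(k,k)$-local for $G_\Delta$, for all large $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item 1 is clear, since here an orbit assignment is a homomorphism. For the
other items, fix an orbit assignment for $A$. Call a map
$h\colon X\to D_\Delta$, where $X\subseteq D_A$, a \emph{chart} if
$h\circ\bar u\in O_{\bar u}$ for all $\bar u\in X^r$. Every $X$ with $|X|\leq m$
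has a chart. To see this for $X\neq\emptyset$, list $X$ in an $m$-tuple
$\bar a$, take the tuple $t$ for the fact $\top(\bar a)$, and send each
$x\in X$ to the entry of $t$ at one position where $x$ occurs.

For item 2, consider atomic formulas in the signature of $B$, including
equalities, whose variables are elements of $A$. Such a formula has at most $r$
variables, so all charts defined on these variables give it the same truth
value. Since $m\geq r+1\geq3$, the true equalities form an equivalence relation,
and replacing one occurrence of a variable by an equivalent variable preserves
truth. The true formulas therefore define a structure on the equivalence
classes. Its substructures of size at most $b$ embed into $B$ by charts, so the
whole structure embeds into $B$. We obtain $h\colon D_A\to D_B$ that satisfies
exactly the true atomic formulas.

Let $R(\bar a)$ be a fact and $t$ its tuple. For every $\iota$, the tuples
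$h\circ\bar a\circ\iota$ and $t\circ\iota$ satisfy the same atomic formulas.
Hence so do $h\circ\bar a$ and $t$. They lie in the same orbit, and thus
$h\circ\bar a\in R^\Delta$.

For item 3, let $r=m=k\geq\max(a,2)$ be such that a program of width $(k-1,k)$
solves $\Csp(\Delta)$. Charts are partial homomorphisms, as one sees by taking
$\iota$ surjective. Two charts on the same set of at most $k$ elements differ
by an element of $G_\Delta$, so a chart extends to every larger set of at most
$k$ elements. Hence the charts form a winning strategy for Duplicator in the
$(k-1,k)$-game. By Theorem~\ref{thm:BD} below, the program does not derive
$\false$ on $A$, and so $A\to\Delta$. \qed
\end{proof}

\subsection{Three combinatorial theorems}
A \emph{line} in $F^n$ is given by a word of length $n$ over $F\cup\{*\}$ that
contains $*$. It consists of the words obtained by replacing all occurrences of
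$*$ by one element of $F$.

\begin{theorem}[Hales and Jewett~\cite{HJ}]\label{thm:HJ}
For every non-empty finite set $F$ and every $q$ there is an $n$ such that
every $q$-coloring of $F^n$ has a monochromatic line.
\end{theorem}

An \emph{ordered poset} is a finite set with a partial order $\sqsubseteq$ and
a linear extension $\leq$ of $\sqsubseteq$.

\begin{theorem}[Ne\v set\v ril and R\"odl; see~\cite{NRposet}]\label{thm:poset}
For all ordered posets $\Omega,\Omega'$ and every $q$ there is an ordered poset
$\Omega''$ with the following property. For every $q$-coloring of the
embeddings of $\Omega$ into $\Omega''$ there is a copy of $\Omega'$ in
$\Omega''$ such that all embeddings into this copy have the same color.
\end{theorem}

A \emph{cover} of a hypergraph $(Z,E)$ is a hypergraph $(\hat Z,\hat E)$ with a
map $\pi\colon\hat Z\to Z$ that satisfies two conditions. First, $\pi$ maps each
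hyperedge bijectively onto a hyperedge, and every member of $E$ arises in this
way. Second, for $\xi\in\hat E$ and $e\in E$ there is $\eta\in\hat E$ with
$\pi(\eta)=e$ and $\pi(\xi\cap\eta)=\pi(\xi)\cap e$.

\begin{theorem}[Otto~\cite{Otto}]\label{thm:otto}
For every $n$, every finite hypergraph has a finite cover $(\hat Z,\hat E)$ in
which all induced subhypergraphs on at most $n$ vertices are acyclic.
\end{theorem}

We use acyclicity in the form of join trees~\cite{BFMY}: for each set of at
most $n$ vertices there is a tree on $\hat E$ in which, for each of these
vertices, the hyperedges containing it form a connected set. (Hyperedges with
an empty or repeated trace on the set are added to a join tree as leaves.)

\section{State of the art}\label{sect:art}

Bodirsky and Dalmau associate with an $\omega$-categorical $\Gamma$ a sound
program of width $(l,k)$, the \emph{canonical} one. (If every instance maps to
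$\Gamma$, we take the empty program.) We use the following part of their main
theorem.

\begin{theorem}[\cite{BD}]\label{thm:BD}
Let $\Gamma$ be $\omega$-categorical, let $A$ be finite, and let $l<k$ and
$a\leq k$. The following are equivalent.
\begin{enumerate}
\item No program of width $(l,k)$ that is sound for $\Gamma$ derives $\false$
on $A$.
\item The canonical $(l,k)$-program of $\Gamma$ does not derive $\false$ on $A$.
\item Duplicator wins the existential $(l,k)$-pebble game on $A$ and $\Gamma$.
\item If $C$ is finite of treewidth at most $(l,k)$ and $C\to A$, then
$C\to\Gamma$.
\end{enumerate}
\end{theorem}

Bodirsky, Kn\"auer and Rudolph~\cite{BKR} carried canonical programs and the
game over to guarded second-order logic, again for each pair $(l,k)$
separately.

For finite templates, Barto and Kozik~\cite{BK} characterized bounded width by
a decidable condition on polymorphisms. Barto~\cite{Barto} proved that bounded
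width implies relational width $(2,3)$, and Kozik~\cite{Kozik} showed that
still weaker consistency along cycles suffices. No condition given by
polymorphism identities characterizes Datalog for infinite templates, even for
reducts of $(\mathbb Q;<)$~\cite{BPR}.

The closest earlier work is by Mottet, Nagy, Pinsker and Wrona~\cite{MNPW}.
They proved the bound $(2r,\max(3r,b))$ on the relational width for those
reducts that have canonical pseudo-WNU polymorphisms of all arities $n\geq3$.
They deduced a collapse for the reducts of several particular structures, and
they proved that Datalog-rewritability is decidable for the logic MMSNP. Their
hypothesis is not necessary for bounded width, but they remark that no class is
known in which their bound fails. We show that there is none among the reducts
of finitely bounded homogeneous structures. Under the stronger assumption of
bounded strict width, smaller bounds are known for expansions of certain
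homogeneous structures~\cite{Wrona,NP}.

For finite promise problems, Atserias and Dalmau~\cite{AD} showed that the
polymorphism condition from the CSP case is necessary but not sufficient for
bounded width. Larrauri~\cite{Larrauri} proved that solvability by the basic
linear and affine relaxations is undecidable.

\section{Cycle-consistent networks}\label{sect:networks}

From now on we fix $\tau$-structures $\Gamma\to\Delta$, oligomorphic groups
$G_\Gamma\leq\Aut(\Gamma)$ and $G_\Delta\leq\Aut(\Delta)$, and numbers
$1\leq r\leq m$.

\subsection{Networks and orbit solutions}

\begin{definition}
A \emph{network} is a finite bipartite multigraph, whose two kinds of nodes are
called \emph{sites} and \emph{constraints}, with the following data.
\begin{itemize}
\item A site $u$ has arity $n_u=r$. A constraint $c$ has a symbol
$R_c\in\tau\cup\{\top\}$, whose arity is denoted by $n_c$.
\item Each node $v$ has a non-empty $G_\Gamma$-invariant relation
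$P_v\subseteq D_\Gamma^{n_v}$. For a constraint, $P_c\subseteq R_c^\Gamma$.
\item Each edge between a constraint $c$ and a site $u$ has a map
$\iota\colon[r]\to[n_c]$ with $P_u=\{t\circ\iota\mid t\in P_c\}$.
\end{itemize}
An \emph{orbit solution} chooses for each node $v$ a $G_\Delta$-orbit $O_v$ of
$n_v$-tuples, such that $O_c\subseteq R_c^\Delta$ for each constraint and
$O_u=\{t\circ\iota\mid t\in O_c\}$ for each edge.
\end{definition}

An edge traversed from $c$ to $u$ has the relation
$\{(t,t\circ\iota)\mid t\in P_c\}$. In the other direction it has the converse
relation. For a walk $p$ from $v$ to $w$, let $\rho_p\subseteq P_v\times P_w$ be
the composition of the relations along $p$; for the empty walk it is the
identity. The network is \emph{cycle-consistent} if $(t,t)\in\rho_p$ for every
node $v$, every closed walk $p$ at $v$, and every $t\in P_v$. This adapts a
notion from the finite case~\cite{Kozik,Zhuk}.

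\begin{lemma}\label{lem:walk}
In a cycle-consistent network, $\rho_p$ depends only on the sequence of nodes
of $p$. If $p'$ and $p$ are walks from $v$ to $w$, and the node sequence of $p'$
is a subsequence of that of $p$, then $\rho_{p'}\subseteq\rho_p$.
\end{lemma}

\begin{proof}
Let $e$ be an edge and $p$ a walk, both from $v$ to $w$. We claim that
$\rho_e\subseteq\rho_p$. By reversing both, we may assume that $v$ is a
constraint. Let $\iota$ be the map of $e$. For $t\in P_v$, the closed walk that
follows $p$ and returns along $e$ relates $t$ to $t$. This means that
$(t,t\circ\iota)\in\rho_p$, as claimed.

In particular, parallel edges have the same relation. For the second statement,
cut $p$ at the positions of the subsequence. We get a closed walk, then one
walk for each edge of $p'$, and then another closed walk. Apply the claim to
the middle parts and cycle consistency to the outer ones. \qed
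\end{proof}

\subsection{The test network}\label{sect:test}
We now replace the class of all cycle-consistent networks by a single finite
network. The idea of recording the absence of bad cycles in a partial order on
automaton states, and of then applying a Ramsey theorem, appears in work of
Brady on chromatic numbers of hypergraphs~\cite{Brady}. The Ramsey step is also
an instance of the method of canonical functions~\cite{BPT}.

The \emph{label} $\lambda$ of a node consists of its kind, its symbol if it has
one, and its relation $P_\lambda$. A \emph{state at $\lambda$} is a pair
$(\lambda',\rho)$, where $\lambda'$ is a label and
$\rho\subseteq P_{\lambda'}\times P_\lambda$ is $G_\Gamma$-invariant. There are
finitely many labels and states. Let $s$ be the largest number of states at one
label. When an edge is traversed from a node labeled $\lambda$ to a node
labeled $\mu$, the state $(\lambda',\rho)$ at $\lambda$ \emph{moves} to the
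state $(\lambda',\rho')$ at $\mu$, where $\rho'$ is $\rho$ composed with the
relation of the edge.

For an ordered poset $\Omega$ we define a network $Q(\Omega)$. Its nodes with
label $\lambda$ are the pairs $(\lambda,x)$, where $x$ maps the states at
$\lambda$ to $\Omega$ and
\begin{equation}\label{eq:node}
x(\lambda,\id)\sqsubseteq x(\lambda,\rho)\quad\text{implies}\quad
\id\subseteq\rho .
\end{equation}
Here $\id$ is the identity relation on $P_\lambda$. A constraint $(\lambda,x)$
and a site $(\mu,y)$ are joined by an edge with map $\iota$ if
$P_\mu=\{t\circ\iota\mid t\in P_\lambda\}$ and the following holds in both
directions of the edge: the value of each state is $\sqsubseteq$ the value of
the state to which it moves.

The \emph{shape} of $(\lambda,x)$ consists of $\lambda$ and the two preorders on
the states at $\lambda$ obtained by pulling back $\sqsubseteq$ and $\leq$ along
$x$. The \emph{test network} $T$ has as nodes the shapes that occur in some
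$Q(\Omega)$, with their labels. Two shapes are joined by an edge with map
$\iota$ if two nodes of these shapes are so joined in some $Q(\Omega)$. Ordered
posets with at most $2s$ elements suffice to produce all nodes and edges of
$T$. The network $T$ itself need not be cycle-consistent.

\begin{proposition}\label{prop:test}
Every cycle-consistent network has an orbit solution if and only if $T$ has an
orbit solution.
\end{proposition}

\begin{proof}
Suppose that $T$ has an orbit solution, and let $Q$ be cycle-consistent.
Consider the pairs $(v,\alpha)$, where $v$ is a node of $Q$ and $\alpha$ is a
state at its label. Take the least preorder with
$(v,\alpha)\sqsubseteq(w,\beta)$ whenever $\alpha$ moves to $\beta$ along an
edge from $v$ to $w$. Let $\Omega$ be its quotient poset, with any linear
extension, and let $x_v(\alpha)$ be the class of $(v,\alpha)$.

Let $v$ have label $\lambda$. If
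$x_v(\lambda,\id)\sqsubseteq x_v(\lambda,\rho)$, then $\rho=\rho_p$ for a closed
walk $p$ at $v$, so \eqref{eq:node} holds. Hence $v\mapsto(\lambda,x_v)$ maps
$Q$ to $Q(\Omega)$, preserving labels, edges and their maps. Taking shapes gives
such a map from $Q$ to $T$, and we pull back the orbit solution along it.

For the converse, note that every $Q(\Omega)$ is cycle-consistent. Indeed, a
closed walk $p$ at $(\lambda,x)$ gives
$x(\lambda,\id)\sqsubseteq x(\lambda,\rho_p)$, and \eqref{eq:node} applies. Let
$\Omega_0$ embed all ordered posets with at most $2s$ elements, and list the
shapes as $\theta_1,\dots,\theta_n$. The shape $\theta_i$ determines the image
$\Theta_i$ of $x$ as an ordered poset, and the nodes of shape $\theta_i$ in
$Q(\Omega)$ correspond to the embeddings of $\Theta_i$ into $\Omega$.

Let $q$ be the number of $G_\Delta$-orbits of tuples of length at most
$\max(a,m)$. Obtain $\Omega_i$ by applying Theorem~\ref{thm:poset} to
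$\Theta_i$, $\Omega_{i-1}$ and $q$. An orbit solution of $Q(\Omega_n)$ is a
$q$-coloring of its nodes. Passing successively to copies of
$\Omega_{n-1},\dots,\Omega_0$, we find an orbit solution of $Q(\Omega_0)$ that
depends only on shapes. All nodes and edges of $T$ are represented in
$Q(\Omega_0)$, so this is an orbit solution of $T$. \qed
\end{proof}

\section{From cycle consistency to the pebble game}\label{sect:amplify}

This section proves the following theorem, for which locality is not needed.

\begin{theorem}\label{thm:amplify}
If $\Pcsp(\Gamma,\Delta)$ is in Datalog, then every cycle-consistent network
has an orbit solution.
\end{theorem}

Connected components can be solved separately. An isolated node has an orbit
solution, because $R^\Gamma\neq\emptyset$ implies $R^\Delta\neq\emptyset$. So we
fix a connected cycle-consistent network $Q$ with node set $V$, where
$|V|\geq2$.

Call $S\subseteq V$ \emph{connected} if it is non-empty and induces a connected
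subgraph. For such an $S$, form the graph on $\{(v,t)\mid v\in S,\ t\in P_v\}$
whose edges are given by the relations of the edges of $Q$ within $S$. Its
connected components are the \emph{$S$-classes}; they play a role similar to
that of connectivity in the Prague instances of~\cite{BK,Barto}. The
$\{v\}$-classes are singletons. If $c$ and $u$ are joined by an edge with map
$\iota$, then $(c,t)$ and $(u,t')$ lie in the same $\{c,u\}$-class exactly when
$t'=t\circ\iota$.

For $v,w\in S$, the pairs in $P_v\times P_w$ at distance at most $j$ in this
graph form a $G_\Gamma$-invariant relation that grows with $j$. There are only
finitely many invariant relations on $P_v\times P_w$. Hence we can fix
$M\geq1$ such that, for every $S$, any two members of an $S$-class are joined
within that class by a path with at most $M$ vertices.

\subsection{Complexes}
The instance that we construct will contain many copies of each node of $Q$.
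We encode a copy by a set, in such a way that the intersection of two sets
tells us for which $S$ their values have to lie in a common $S$-class.

We work with \emph{points}, each of which has a \emph{sort} in $V$. A
\emph{cell of type $v$} is a set that contains no point of sort $v$ and exactly
one point of every other sort. For a subset $\sigma$ of a cell, let $S(\sigma)$
be the set of sorts that do \emph{not} occur in $\sigma$.

\begin{definition}
A \emph{face} of a set of cells is a subset $\sigma$ of one of the cells such
that $S(\sigma)$ is connected. A \emph{complex} is a non-empty finite set $C$
of cells such that the intersection of any two cells is a face. We write
$\pt(C)$ for the set of its points. A \emph{copy} of $C$ is its image under an
injective map on points that preserves sorts.
\end{definition}

The cells and the empty set are faces, and a non-empty subset of a complex is a
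complex. Moreover, \emph{the intersection of two faces of a complex is a face}.
If $\sigma$ and $\sigma'$ lie in one cell, of type $v$, then
$S(\sigma\cap\sigma')=S(\sigma)\cup S(\sigma')$ is a union of two connected sets
containing $v$. If they lie in cells $f$ and $g$, apply this twice to
$\sigma\cap\sigma'=(\sigma\cap(f\cap g))\cap\sigma'$.

\begin{definition}
A non-empty finite family $(C_i)_{i\in I}$ of complexes is \emph{$N$-sparse} if
the following hold.
\begin{description}
\item[(S1)] For $i\neq j$, the set $\sigma_{ij}:=\pt(C_i)\cap\pt(C_j)$ is a
face of $C_i$ and of $C_j$.
\item[(S2)] For every set $Y$ of at most $N$ faces of members, there is a tree
on $I$ in which $\{i\mid y\text{ is a face of }C_i\}$ is connected for each
$y\in Y$.
\end{description}
\end{definition}

The union of a sparse family is a complex. Indeed, let $f\in C_i$ and
$g\in C_j$ with $i\neq j$. Then $g\cap\sigma_{ij}$ is a face of $C_j$ inside
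$\sigma_{ij}$, hence a face of $C_i$, and $f\cap g$ is its intersection with
$f$. Similarly,
\begin{equation}\label{eq:trace}
\text{if $\sigma$ is a face of the union, then $\sigma\cap\pt(C_i)$ is a face
of $C_i$,}
\end{equation}
since for a face $\sigma$ of $C_j$ with $j\neq i$ this set is
$\sigma\cap\sigma_{ij}$.

\begin{lemma}\label{lem:replace}
Let $(C_i)_{i\in I}$ be $N$-sparse. For each $i$, let $\mathcal C_i$ be an
$N$-sparse family whose union $C_i^+$ contains $C_i$. Suppose that
$\pt(C_i^+)\cap\pt(C_j^+)=\sigma_{ij}$ for $i\neq j$. Then the members of all
the $\mathcal C_i$ together form an $N$-sparse family.
\end{lemma}

\begin{proof}
Let $C\in\mathcal C_i$ and $C'\in\mathcal C_j$ with $i\neq j$.
By~\eqref{eq:trace}, $\sigma:=\sigma_{ij}\cap\pt(C)$ is a face of $C$. It lies
in $\sigma_{ij}$, so it is a face of $C_j^+$. By~\eqref{eq:trace} again,
$\pt(C)\cap\pt(C')=\sigma\cap\pt(C')$ is a face of $C'$. It lies in $\sigma$, so
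it is also a face of $C$. This proves (S1).

For (S2), let $Y$ be given. Choose a tree on $I$ for those members of $Y$ that
are faces of some $C_i$. Suppose that $y\in Y$ is a face of $C_i^+$ and of
$C_j^+$, where $i\neq j$. Then $y\subseteq\sigma_{ij}$, so $y$ is a face of
$C_i$ and of $C_j$. It follows that $\{i\mid y\text{ is a face of }C_i^+\}$ is
connected for every $y\in Y$.

Replace each vertex $i$ by a tree on $\mathcal C_i$ for the members of $Y$ that
are faces of $C_i^+$. Replace each edge $ij$ by an edge between a member of
$\mathcal C_i$ and a member of $\mathcal C_j$ that both have $\sigma_{ij}$ as a
face. Every common face of $C_i^+$ and $C_j^+$ is a face of these two members,
so the resulting tree is as required. \qed
\end{proof}

The next lemma provides sparse families in which cells are shared many times.

\begin{lemma}\label{lem:glue}
For every complex $F$ and all $N,d\geq1$ there is an $N$-sparse family
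$(F^\xi)_{\xi\in E}$ of copies of $F$ whose union has at most $|E||F|/d$ cells.
The copies are given by maps $x\mapsto x^\xi$ such that $x^\xi=y^\eta$ implies
$x=y$.
\end{lemma}

\begin{proof}
Take the hypergraph on $F\times[d]$ whose hyperedges are the graphs of all
functions $F\to[d]$. Apply Theorem~\ref{thm:otto} with $n=N|F|$, and let $E$ be
the set of hyperedges of the cover. For $f\in F$, each $\xi\in E$ has exactly
one vertex $\xi(f)$ above $\{f\}\times[d]$. For $x\in\pt(F)$ define the point
\[
x^\xi:=\bigl(x,\ (\xi(f))_{f\in F,\;x\notin f}\bigr),
\]
of the same sort as $x$. Then $x^\xi=x^\eta$ if and only if $x$ belongs to all
cells $f$ with $\xi(f)\neq\eta(f)$. For $\xi\neq\eta$ there is at least one such
cell, and the intersection of these cells is a face. This gives (S1).

For each face $y$ of a member, write $y=\sigma^\xi$ and put
$Z_y:=\{\xi(f)\mid\sigma\not\subseteq f\}$. Then $y$ is a face of $F^\eta$ if
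and only if $Z_y\subseteq\eta$. Given at most $N$ faces, take a join tree for
the union of their sets $Z_y$. The hyperedges that contain $Z_y$ form an
intersection of subtrees, which is connected. This gives (S2).

Finally, let $\xi\in E$ and $f\in F$. By the definition of a cover, at least
$d$ hyperedges $\eta$ agree with $\xi$ on all cells other than $f$, and these
satisfy $f^\eta=f^\xi$. So every cell of the union arises from at least $d$
pairs $(f,\eta)$. \qed
\end{proof}

\subsection{Strategies on complexes}

\begin{definition}
Let $K\geq2$. A \emph{$K$-strategy} on a complex has a non-empty set $\cH_X$
for each set $X$ of at most $K$ faces. The members of $\cH_X$ are maps that
assign an $S(\sigma)$-class to each $\sigma\in X$. We require the following.
\begin{description}
\item[(H1)] For $Y\subseteq X$, the restrictions to $Y$ of the members of
$\cH_X$ are exactly the members of $\cH_Y$.
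\item[(H2)] If $h\in\cH_X$ and $\sigma\subseteq\sigma'$ are in $X$, then
$h(\sigma')\subseteq h(\sigma)$.
\item[(H3)] Let $\sigma,\sigma'$ be faces, possibly equal, and let
$v\in S(\sigma)$, $v'\in S(\sigma')$ and $z\in S(\sigma\cap\sigma')$. Then there
is a walk $p$ from $v$ to $v'$ through $z$ such that for each
$(t,t')\in\rho_p$ some $h\in\cH_{\{\sigma,\sigma'\}}$ has $(v,t)\in h(\sigma)$
and $(v',t')\in h(\sigma')$.
\end{description}
\end{definition}

By (H2), the value on a face determines the values on the faces inside it.
Condition (H3) says that the values on two faces can vary at every sort where
the faces share no point. Taking $\sigma=\sigma'$ and $v=v'=z$ in (H3), and
using (H1), we get:
\begin{description}
\item[(H4)] For $\sigma\in X$, every $S(\sigma)$-class equals $h(\sigma)$ for
some $h\in\cH_X$.
\end{description}
A strategy passes to copies and to non-empty subsets of a complex.

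We need two kinds of complexes. Let $c$ and $u$ be adjacent in $Q$. Take one
point of each sort, and obtain two cells by omitting the point of sort $c$ or
the point of sort $u$. These two cells form the \emph{edge complex} of $c$ and
$u$.

Now let $F$ be a complex whose cells all have the same type $v$, and write
$f(z)$ for the point of sort $z$ in $f$. We regard $(f_1,\dots,f_n)\in F^n$ as
the cell of type $v$ whose point of sort $z$ is $(f_1(z),\dots,f_n(z))$. For
$f,g\in F^n$, the set $S(f\cap g)=\bigcup_iS(f_i\cap g_i)$ is connected. Hence
$F^n$ is a complex.

\begin{lemma}\label{lem:basic}
An edge complex has a $K$-strategy for every $K$. If $F$ has a $K$-strategy and
all its cells have the same type, then $F^n$ has a $K$-strategy.
\end{lemma}

\begin{proof}
Let the edge complex have cells $f$ and $g$, whose types are the constraint $c$
and the site $u$. Let $\iota$ be the map of an edge between $c$ and $u$. For
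$t\in P_c$, let $h_t(\sigma)$ be the $S(\sigma)$-class of $(c,t)$ if
$\sigma\subseteq f$, and that of $(u,t\circ\iota)$ if $\sigma\subseteq g$. The
two classes coincide when both cases apply. The restrictions of the maps $h_t$
satisfy (H1) and (H2).

For (H3), note that here $S(\sigma\cap\sigma')=S(\sigma)\cup S(\sigma')$. Let
$\sigma$ and $\sigma'$ lie in cells of types $w$ and $w'$. Let $p$ go from $v$
to $w$ inside $S(\sigma)$, visiting all its nodes. Let it then step to $w'$ if
$w'\neq w$, and continue to $v'$ inside $S(\sigma')$, visiting all its nodes.
Given a sequence of values along $p$, choose $t\in P_c$ that induces the values
at these occurrences of $w$ and $w'$. Then $h_t$ is as required.

For a face $\sigma$ of $F^n$, let $\sigma^{(i)}$ be the set of $i$-th coordinates
of its points. This is a face of $F$ with $S(\sigma^{(i)})=S(\sigma)$. Take all
maps $\sigma\mapsto h(\sigma^{(i)})$, where $i\in[n]$ and $h$ comes from the
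strategy on $F$. They satisfy (H1) and (H2). If $z\in S(\sigma\cap\sigma')$,
then $z\in S(\sigma^{(i)}\cap\sigma'^{(i)})$ for some $i$, and (H3) follows from
(H3) in that coordinate. \qed
\end{proof}

\begin{lemma}\label{lem:union}
For every $K\geq2$ there is an $N\geq K$ with the following property. If every
member of an $N$-sparse family has an $N$-strategy, then the union of the
family has a $K$-strategy.
\end{lemma}

\begin{proof}
Put $\ell:=M^{|V|}$, $n:=2K\ell$ and $N:=2(2n+K)$. Let $(C_i)_{i\in I}$ be the
family, with strategies $\cH^i$. The letter $X$ will denote a set of at most
$K$ faces of the union.

A \emph{tree formula} $\phi$ on $X$ is a finite tree with the following data.
\begin{itemize}
\item Each vertex $\nu$ has an index $i(\nu)\in I$ and a \emph{bag} $X_\nu$ of
at most $N$ faces of $C_{i(\nu)}$. Indices may repeat.
\item Each edge carries a face that lies in the bags of both its ends.
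\item Each $\sigma\in X$ is attached to one vertex whose bag contains $\sigma$.
Such vertices are \emph{marked}.
\end{itemize}
A \emph{solution} chooses $h_\nu\in\cH^{i(\nu)}_{X_\nu}$ for all $\nu$, so that
the two ends of each edge agree on its face. A solution induces a map on $X$,
and we write $[\phi]$ for the set of these maps. By (H4), solutions can be built
outwards from any vertex, so $[\phi]\neq\emptyset$.

By (H1) and (H4), two operations leave $[\phi]$ unchanged: deleting an unmarked
vertex of degree one, and deleting from a bag a face that is neither attached
there nor carried by an incident edge. We call $\phi$ \emph{reduced} if neither
operation applies.

\medskip\noindent\emph{Step 1: chains.}
A \emph{chain} consists of faces $\sigma_0,\dots,\sigma_j$ and indices
$i_1,\dots,i_j$, where $j\geq1$, such that $\sigma_{e-1}$ and $\sigma_e$ are
faces of $C_{i_e}$ for $e\in[j]$. A solution of the chain is a sequence of maps
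$h_e\in\cH^{i_e}_{\{\sigma_{e-1},\sigma_e\}}$ with
$h_e(\sigma_e)=h_{e+1}(\sigma_e)$ for $e<j$. Put
\[
S_e:=S(\sigma_{e-1}\cap\sigma_e)\qquad\text{and}\qquad
\kappa:=\sigma_0\cap\dots\cap\sigma_j .
\]
A face has at most one point of each sort, so $S(\kappa)=S_1\cup\dots\cup S_j$.
Each $S_e$ is connected, and $S_e$ and $S_{e+1}$ both contain $S(\sigma_e)$.
Hence $S(\kappa)$ is connected, and $\kappa$ is a face.

Apply (H3) to each link of the chain, using one fixed node of $S(\sigma_e)$ at
each junction, and concatenate the walks. This proves:
\begin{quote}
$(*)$ Given $v\in S(\sigma_0)$, $v'\in S(\sigma_j)$ and nodes $z_e\in S_e$,
there is a walk $p$ from $v$ to $v'$ that visits $z_1,\dots,z_j$ at weakly
increasing positions and has the following property. For each $(t,t')\in\rho_p$,
some solution of the chain has $(v,t)\in h_1(\sigma_0)$ and
$(v',t')\in h_j(\sigma_j)$.
\end{quote}

Call the chain \emph{saturated} if $[j]$ can be divided into $M$ non-empty
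intervals, on each of which the union of the $S_e$ is $S(\kappa)$. We claim that
in a saturated chain, any $S(\sigma_0)$-class $\alpha$ and $S(\sigma_j)$-class
$\beta$ that lie in a common $S(\kappa)$-class are the two end values of a
solution.

To see this, pick $(v,t)\in\alpha$ and $(v',t')\in\beta$. By the choice of $M$,
there is a walk $p'=(w_1,\dots,w_{M'})$ from $v$ to $v'$ inside $S(\kappa)$,
with $M'\leq M$ and $(t,t')\in\rho_{p'}$. For each $i\leq M'$, choose $e$ in the
$i$-th interval with $w_i\in S_e$, and put $z_e:=w_i$. Choose the other $z_e$
arbitrarily. Consecutive nodes of $p'$ are distinct, so $p'$ is a subsequence of
the walk $p$ given by $(*)$. By Lemma~\ref{lem:walk} we have $(t,t')\in\rho_p$,
and the claim follows.

\emph{Every chain with $\ell$ links has a saturated subchain of consecutive
links.} Indeed, we show by induction on $i\geq1$ that a sequence of $M^i$
non-empty subsets of an $i$-element set contains $M$ consecutive non-empty
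intervals with the same union. Divide the sequence into $M$ intervals of length
$M^{i-1}$. Either each of them has the whole set as its union, or $i\geq2$ and
the inductive hypothesis applies to one of them.

\medskip\noindent\emph{Step 2: for every tree formula $\phi$ on $X$ there is a
reduced $\psi$ on $X$ with at most $n$ vertices and $[\psi]\subseteq[\phi]$.}
Choose $\psi$ with $[\psi]\subseteq[\phi]$ and with as few vertices as possible,
and reduce it. All its leaves are marked, so there are at most $K$ of them.
Hence all degrees are at most $K$, and all bags have size at most $2K$. At most
$2K$ vertices are marked or have degree at least three. Unless $\psi$ is a
single vertex, the other vertices have degree two and form fewer than $2K$
paths.

Suppose that $\psi$ has more than $n$ vertices. Then one of these paths has at
least $\ell$ vertices. Its vertices are the links of a chain, whose faces are
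those on the incident edges. By Step 1, some consecutive vertices
$\nu_1,\dots,\nu_j$ form a saturated chain $\sigma_0,\dots,\sigma_j$. Let
$\nu_0$ and $\nu_{j+1}$ be their outer neighbors. Delete $\nu_1,\dots,\nu_j$,
add $\kappa$ to the bags of $\nu_0$ and $\nu_{j+1}$, and join these two vertices
by an edge carrying $\kappa$.

In a solution of the new formula, $h_{\nu_0}(\sigma_0)$ and
$h_{\nu_{j+1}}(\sigma_j)$ lie in one $S(\kappa)$-class, by (H2). By Step 1 we
can fill in the deleted vertices and obtain a solution of $\psi$ that induces
the same map on $X$. This contradicts the minimality of $\psi$.

\medskip\noindent\emph{Step 3: let $\phi_1,\phi_2$ be tree formulas on
$X_1,X_2$, where $X=X_1\cup X_2$ has at most $K$ elements. Then there is a tree
formula $\psi$ on $X$ such that each member of $[\psi]$ restricts to members of
$[\phi_1]$ and of $[\phi_2]$.}
By Step 2 we may assume that $\phi_1$ and $\phi_2$ are reduced and have at most
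$n$ vertices each. The union $Y$ of all their bags then has at most $2n+K$
elements. Let $Y_i$ be the set of faces of $C_i$ in $Y$, and take a tree on $I$
for $Y$ as in (S2).

As long as the tree has an edge $ij$ with $Y_i\subseteq Y_j$, contract this edge
and keep the vertex $j$. This preserves the connectivity condition. In the end,
every $Y_i$ with $i\in I$ is contained in $Y_j$ for a remaining vertex $j$. Root
the remaining tree. For each vertex $j$ other than the root, $Y_j$ contains a
face that is absent at the parent, and $j$ is the topmost vertex with that face.
So there are at most $|Y|$ edges.

Let the edge $ij$ carry $\sigma_{ij}$. Let the bag of $j$ consist of $Y_j$ and
the faces on its edges; it has at most $2|Y|\leq N$ elements. Attach each face
of $X$ to a vertex whose bag contains it. This defines $\psi$.

Let $(h_j)$ be a solution of $\psi$. If $ij$ is an edge and $y\in Y_i\cap Y_j$,
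then $y\subseteq\sigma_{ij}$, and so $h_i(y)=h_j(y)$ by (H2). By connectivity,
the $h_j$ define one map $h$ on $Y$. We claim that $h|_{Y_i}\in\cH^i_{Y_i}$ for
every $i\in I$. This is clear for the remaining vertices.

If $i$ was contracted, then $Y_i\subseteq Y_j$ for a remaining $j\neq i$, and
all faces in $Y_i$ lie in $\sigma_{ij}$. Extend $h|_{Y_i}$ within $\cH^j$ to
$Y_i\cup\{\sigma_{ij}\}$. By (H4), some member of
$\cH^i_{Y_i\cup\{\sigma_{ij}\}}$ has the same value on $\sigma_{ij}$. By (H2) it
agrees with $h$ on $Y_i$, which proves the claim. Hence the restrictions of $h$
to the bags of $\phi_1$ and $\phi_2$ are solutions of these formulas.

\medskip\noindent\emph{Step 4: the strategy.}
A set with at most one face has a tree formula with one vertex, so by Step 3
every $X$ has a tree formula. By Step 3 the sets $[\phi]$, for $\phi$ on $X$,
are directed downwards. By Step 2 each of them contains one of finitely many
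such sets. Hence there is a least one, and we call it $\cH_X$.

Let $Y\subseteq X$. Forgetting the attachments of $X\setminus Y$ gives a formula
on $Y$, so the restriction of $\cH_X$ to $Y$ contains $\cH_Y$. Step 3 gives the
reverse inclusion. This is (H1).

Faces $\sigma\subseteq\sigma'$ are faces of a common $C_i$, so there is a
formula on $\{\sigma,\sigma'\}$ with one vertex. Together with (H1), this gives
(H2).

Finally, a reduced formula that defines $\cH_{\{\sigma,\sigma'\}}$ is a chain
from $\sigma_0=\sigma$ to $\sigma_j=\sigma'$. Since
$\kappa\subseteq\sigma\cap\sigma'$, every $z\in S(\sigma\cap\sigma')$ lies in
some $S_e$. Now $(*)$ gives (H3). \qed
\end{proof}

\subsection{A Ramsey theorem for sparse families}
Sparse random instances are a standard means of defeating consistency
algorithms~\cite{FV,AD,CZ}. In our setting the cells to be colored overlap, and
Ramsey theorems that exclude all short cycles are then very difficult, already
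for the edges of a graph~\cite{RR}. We avoid this difficulty by allowing the
powers $F^n$ as members of a sparse family. They contain many short cycles, but
Lemma~\ref{lem:basic} shows that these do no harm.

Two devices in the proof are due to Ne\v set\v ril and R\"odl. One is to fill
the hyperedges of a sparse hypergraph at random~\cite{NRprob}. The other is to
treat one type at a time using the Hales--Jewett theorem, as in the partite
construction~\cite{NRpartite}.

\begin{lemma}\label{lem:ramsey}
Let $W$ be a complex, let $F\neq\emptyset$ be the set of its cells of type $v$,
and let $N,q\geq1$. There are an $n$ and an $N$-sparse family of copies of $W$,
$F$ and $F^n$ with the following property. For every $q$-coloring of the cells
of its union, the union contains a copy of $W$ whose cells of type $v$ all have
the same color.
\end{lemma}

\begin{proof}
Call such a copy of $W$ \emph{good}. Take $n$ from Theorem~\ref{thm:HJ}, and let
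$L_1,\dots,L_e$ be the lines of $F^n$. Each line $L$ is a copy of $F$. Moreover,
\begin{equation}\label{eq:gate}
\text{if $\sigma$ is a face of $F^n$, then $\sigma\cap\pt(L)$ is a face of $L$.}
\end{equation}
To see this, let $\sigma$ lie in the cell $(f_1,\dots,f_n)$. Let $i$ be a
position of $*$ in the word of $L$, and let $f^*\in L$ be obtained by
substituting $f_i$ for $*$. A point of $L$ is determined by its $i$-th
coordinate, so $\sigma\cap\pt(L)=\sigma\cap f^*$. This is an intersection of two
faces, and it lies in $f^*$.

For $j=0,\dots,e$ we construct:
\begin{itemize}
\item an $N$-sparse family $\mathcal U_j$ of copies of $W$, $F$ and $F^n$, with
union $U_j$;
\item an auxiliary $N$-sparse family $\mathcal Z_j$ of copies of $F^n$, with one
map $\nm$ from its points to $\pt(F^n)$ that restricts to an isomorphism on each
member;
\item a set $\mathcal P_j$ of members of $\mathcal Z_j$ that are contained in
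$U_j$.
\end{itemize}
For $C\in\mathcal Z_j$, let $C|L$ be the set of cells of $C$ whose names are in
$L$. We maintain the following property.
\begin{quote}
$(\dagger_j)$ For every $q$-coloring of $U_j$, either $U_j$ contains a good copy
of $W$, or there is $C\in\mathcal P_j$ such that none of $C|L_1,\dots,C|L_j$ is
monochromatic.
\end{quote}
For $j=e$ the second alternative is impossible by the choice of $n$, so
$\mathcal U_e$ proves the lemma. For $j=0$, let all three consist of $F^n$
alone.

Suppose that stage $j<e$ has been constructed, and put $L:=L_{j+1}$. If
$\mathcal P_j$ is empty, we change nothing. Otherwise, let $F'$ be the union of
the $C|L$ with $C\in\mathcal P_j$. This is a complex.

\medskip\noindent\emph{Extensions of $F'$.}
The family $(C|L)_{C\in\mathcal Z_j}$ is $N$-sparse. For (S1), the common points
of $C|L$ and $C'|L$ are the points of the face $\pt(C)\cap\pt(C')$ whose names
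are in $\pt(L)$. By~\eqref{eq:gate} they form a face of both. For (S2), a face
of $C|L$ is a face of $C'|L$ exactly when it is a face of $C'$. So the trees for
$\mathcal Z_j$ can be used again.

For $C\in\mathcal P_j$, obtain $\mathcal E_C$ from this family as follows.
Replace the one member $C|L$ by a copy of $W$ whose cells of type $v$ are those
of $C|L$ and whose other points are new. By Lemma~\ref{lem:replace},
$\mathcal E_C$ is $N$-sparse. Put also $\mathcal E_0:=\mathcal U_j$. We call the
elements of $\mathcal P_j\cup\{0\}$ \emph{options}, and write $p$ for their
number. For every option $o$, the union of $\mathcal E_o$ contains $F'$.

\medskip\noindent\emph{Choosing the extensions at random.}
Choose $d$ with $q^{|F'|/d}(1-1/p)<1$, and let $(F'^\xi)_{\xi\in E}$ be given by
Lemma~\ref{lem:glue}. For a $q$-coloring of its union, call an option $o$
\emph{right at $\xi$} in the following two cases:
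\begin{itemize}
\item $o=C\in\mathcal P_j$, and $(C|L)^\xi$ is monochromatic;
\item $o=0$, and $(C|L)^\xi$ is monochromatic for no $C\in\mathcal P_j$.
\end{itemize}
At every $\xi$ at least one option is right. Choose options $o(\xi)$ uniformly
and independently. The probability that there is a coloring for which no
$o(\xi)$ is right at $\xi$ is at most
\[
q^{|E||F'|/d}\,(1-1/p)^{|E|}<1 .
\]
So we can fix the options such that for every coloring some $o(\xi)$ is right at
$\xi$.

\medskip\noindent\emph{The next stage.}
Extend each map $x\mapsto x^\xi$ to the points outside $\pt(F')$, using a
separate new point of the sort of $x$ for each pair $(x,\xi)$. Let
$\mathcal U_{j+1}$ consist of the members of all the families
$\mathcal E_{o(\xi)}^\xi$. Let $\mathcal Z_{j+1}$ consist of the members of all
the families $\mathcal Z_j^\xi$. Both are $N$-sparse by
Lemma~\ref{lem:replace}. Put $\nm(x^\xi):=\nm(x)$, which is well defined by
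Lemma~\ref{lem:glue}, and put
\[
\mathcal P_{j+1}:=\{C^\xi\mid C\in\mathcal P_j,\ o(\xi)=0\}.
\]

Given a coloring of $U_{j+1}$, take $\xi$ such that $o(\xi)$ is right at $\xi$.
If $o(\xi)=C$, then the copy of $W$ inserted into $\mathcal E_C^\xi$ is good. If
$o(\xi)=0$, apply $(\dagger_j)$ to $U_j^\xi$. We get a good copy of $W$, or a
member $C^\xi$ of $\mathcal P_{j+1}$ in which none of the first $j$ lines is
monochromatic. In the latter case $C^\xi|L$ is not monochromatic either, because
$0$ is right at $\xi$. This proves $(\dagger_{j+1})$. \qed
\end{proof}

\begin{corollary}\label{cor:complex}
For all $K\geq2$ and $q\geq1$ there is a complex $W$ that has a $K$-strategy and
the following property. For every $q$-coloring of $W$ there are colors
$(\chi_v)_{v\in V}$ such that, for any two adjacent nodes $c$ and $u$, there are
cells $f,g\in W$ of types $c,u$ and colors $\chi_c,\chi_u$ with
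$S(f\cap g)=\{c,u\}$.
\end{corollary}

\begin{proof}
Let $V=\{v_1,\dots,v_e\}$. Put $K_e:=K$, and for $j=e,\dots,0$ let $K_{j-1}$ be
the number that Lemma~\ref{lem:union} gives for $K_j$. Let $W_0$ be the union of
edge complexes on disjoint sets of points, one for each pair of adjacent nodes.
These form an $N$-sparse family for every $N$, since the only face shared by two
members is the empty one, which is a face of all members. By
Lemmas~\ref{lem:basic} and~\ref{lem:union}, $W_0$ has a $K_0$-strategy. It has
cells of all types.

Let $W_j$ be the union of the family that Lemma~\ref{lem:ramsey} gives for
$W_{j-1}$, $v_j$, $K_{j-1}$ and $q$. By induction and Lemma~\ref{lem:basic}, all
members of this family have $K_{j-1}$-strategies. So $W_j$ has a $K_j$-strategy.
Put $W:=W_e$. Given a coloring of $W$, pass successively to good copies of
$W_{e-1},\dots,W_0$. In the last copy, the color of a cell depends only on its
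type. \qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amplify}}
Let $\Pi$ solve $\Pcsp(\Gamma,\Delta)$. Let $\Gamma_\equiv$ and $\Delta_\equiv$
be the expansions by a new binary symbol $\equiv$ that denotes equality. Then
$\Pcsp(\Gamma_\equiv,\Delta_\equiv)$ is solved by the following program
$\Pi_\equiv$. It computes the equivalence relation generated by $\equiv$, closes
a copy of each $\tau$-relation under this equivalence, and runs $\Pi$ on the
copies. This is correct because the structure on which $\Pi$ is run is
homomorphically equivalent to the quotient of the input. Choose
$K\geq\max(3,a)$ such that $\Pi_\equiv$ has width $(K-1,K)$.

Let $q$ be the number of $G_\Delta$-orbits of tuples of length at most
$\max(a,m)$. Take $W$ and its $K$-strategy $\cH$ from
Corollary~\ref{cor:complex}. We define a finite structure $J$. For each cell
$f\in W$ of type $v$, it has the elements $(f,1),\dots,(f,n_v)$. Its relations
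are as follows.
\begin{itemize}
\item If the type of $f$ is a constraint $c$ with $R_c\in\tau$, then $R_c$ holds
on $((f,1),\dots,(f,n_c))$.
\item If a constraint $c$ and a site $u$ are joined by an edge with map $\iota$,
and $f,g$ are cells of types $c,u$ with $S(f\cap g)=\{c,u\}$, then
$(g,i)\equiv(f,\iota(i))$ for all $i\in[r]$.
\end{itemize}

We show that Duplicator wins the $(K-1,K)$-game on $J$ and $\Gamma_\equiv$.
Given at most $K$ elements of $J$, let $X$ be the set of their cells. For
$h\in\cH_X$ and $f\in X$ of type $v$, the class $h(f)$ is a singleton
$\{(v,t)\}$, and we send $(f,i)$ to $t(i)$. By (H1), the maps obtained in this
way are closed under restrictions and extend to every larger domain with at most
$K$ elements.

These maps preserve the $\tau$-relations, since $P_c\subseteq R_c^\Gamma$. Now
let $f,g\in X$ be as in the definition of $\equiv$. Restrict $h$ to $\{f,g\}$
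and extend it to $\{f,g,f\cap g\}$. By (H2), $h(f)=\{(c,t)\}$ and
$h(g)=\{(u,t')\}$ lie in the same $\{c,u\}$-class. So $t'=t\circ\iota$, and
$\equiv$ is preserved as well.

By Theorem~\ref{thm:BD}, $\Pi_\equiv$ does not derive $\false$ on $J$. Hence
there is a homomorphism from $J$ to $\Delta_\equiv$. Color each cell $f$ of type
$v$ by the $G_\Delta$-orbit of the image of $((f,1),\dots,(f,n_v))$. By the
definition of $J$, and since every node of $Q$ lies on an edge, the colors
$\chi_v$ from Corollary~\ref{cor:complex} form an orbit solution of $Q$. \qed

\section{Datalog for $\omega$-categorical structures}\label{sect:main}

\subsection{The characterization}

\begin{theorem}\label{thm:main}
Let $\Gamma\to\Delta$ be $\tau$-structures, and let $G_\Gamma\leq\Aut(\Gamma)$
and $G_\Delta\leq\Aut(\Delta)$ be oligomorphic. Suppose that $\Delta$ is
$(r,m)$-local for $G_\Delta$. Put $k:=\max(3r,m)$ and $k':=\max(k,a)$. The
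following are equivalent.
\begin{enumerate}
\item Some Datalog program solves $\Pcsp(\Gamma,\Delta)$.
\item Every cycle-consistent network has an orbit solution.
\item The test network has an orbit solution.
\item $(\Gamma,\Delta)$ has relational width $(2r,k)$.
\item If $A$ is finite and Duplicator wins the existential $(2r,k')$-pebble game
on $A$ and $\Gamma$, then $A\to\Delta$.
\item The canonical $(2r,k')$-program of $\Gamma$ solves $\Pcsp(\Gamma,\Delta)$.
\item For every finite $A\not\to\Delta$ there is a finite $C$ of treewidth at
most $(2r,k')$ with $C\to A$ and $C\not\to\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication from 1 to 2 is Theorem~\ref{thm:amplify}, and 2 and 3 are
equivalent by Proposition~\ref{prop:test}.

To show that 2 implies 4, let $A$ have a $(2r,k)$-system over $\Gamma$. Closing
all lists under $G_\Gamma$ gives another such system, so we may assume that the
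lists are invariant. For tuples $u,v,\dots$ over $A$, write $\cL_{uv\dots}$ for
the list of the set of their entries.

We define a network. Its sites are the tuples $u\in D_A^r$, with
$P_u:=\{h\circ u\mid h\in\cL_u\}$. Its constraints are the facts $c=R(\bar a)$
of $A$, with symbol $R$ and $P_c:=\{h\circ\bar a\mid h\in\cL_c\}$. For $R=\top$
we put $\cL_c:=\cL_{\bar a}$, which exists since $m\leq k$. For every $\iota$,
there is an edge with map $\iota$ between $R(\bar a)$ and $\bar a\circ\iota$.
The lists agree on small sets, so this is a network.

We claim that for every walk $p$ from a site $u$ to a site $v$,
\[
(h\circ u,\ h\circ v)\in\rho_p\qquad\text{for all }h\in\cL_{uv}.
\]
This is clear for the empty walk. Otherwise $p$ begins with $u,c,w$. Since
$3r\leq k$, we can extend $h$ to some $h'\in\cL_{uvw}$. The restriction of $h'$
to the at most $2r$ entries of $u$ and $w$ extends to a member of $\cL_c$. So the
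first two edges of $p$ relate $h\circ u$ to $h'\circ w$. By induction, the rest
of $p$ relates $h'\circ w$ to $h\circ v$. This proves the claim.

The claim gives cycle consistency at sites. A non-empty closed walk at a
constraint $c$ has the form $c,u,\dots,v,c$. Each $h\in\cL_c$ restricts to a
member of $\cL_{uv}$, so the claim gives cycle consistency at $c$ as well. By 2,
the network has an orbit solution. Its values on the sites form an orbit
assignment for $A$: for the fact $c$, take any $t\in O_c$. By locality,
$A\to\Delta$.

Next, 4 implies 5. Given a winning strategy, let each list consist of the
members of the strategy with the appropriate domain. Since $k'\geq\max(k,a)$,
these lists are non-empty and form a $(2r,k)$-system.

Items 5, 6 and 7 are equivalent by Theorem~\ref{thm:BD}, and 6 trivially
implies 1. \qed
\end{proof}

Together with item 3 of Proposition~\ref{prop:local}, this gives a
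characterization that assumes nothing beyond $\omega$-categoricity. Here
$\Delta=\Gamma$, and both groups are $\Aut(\Gamma)$.

\begin{corollary}\label{cor:all}
Let $\Gamma$ be $\omega$-categorical. Then $\Csp(\Gamma)$ is in Datalog if and
only if there are $r\leq m$ such that $\Gamma$ is $(r,m)$-local and the test
network for $r$ and $m$ has an orbit solution. In this case $\Gamma$ has
relational width $(2r,\max(3r,m))$ for every pair $(r,m)$ for which it is local.
\end{corollary}

\subsection{Applications to constraint satisfaction}\label{sect:appl}

\begin{corollary}\label{cor:reducts}
Let $B$ be homogeneous, with relations of arity at most $r\geq2$ and bounds of
size at most $b$. Let the $\tau$-structure $\Gamma$ be a first-order reduct of
$B$.
\begin{enumerate}
\item If $\Csp(\Gamma)$ is in Datalog, then $\Gamma$ has relational width
$(2r,\max(3r,b))$, and the canonical program of width $(2r,\max(3r,b,a))$ solves
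$\Csp(\Gamma)$.
\item There is an algorithm that, given the signature and the bounds of $B$ and
quantifier-free definitions of the relations of $\Gamma$, decides whether
$\Csp(\Gamma)$ is in Datalog.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:local}, Theorem~\ref{thm:main} applies with
$\Delta=\Gamma$, $G_\Gamma=G_\Delta=\Aut(B)$ and $m=\max(r+1,b)$. This gives
item 1.

The orbits of $n$-tuples of $B$ are their atomic types. They can be listed by
going through the structures with at most $n$ elements into which no bound
embeds. An invariant relation is a finite set of orbits. Inclusions and images
under $t\mapsto t\circ\iota$ can be read off the atomic types, and a composition
of two relations is found by listing the orbits of concatenations of three
tuples. Hence we can compute the labels, the states and their moves. From the
ordered posets with at most $2s$ elements we then compute the test network. It
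has finitely many candidates for an orbit solution, and we try them all. \qed
\end{proof}

\begin{example}
A \emph{normal representation} of a finite relation algebra is a homogeneous
structure with binary relations, whose bounds have at most three elements and
can be read off the algebra. Its CSP is the network satisfaction problem of the
algebra. Bodirsky and Kn\"auer~\cite{BKn} showed that solvability of this
problem by local consistency is undecidable for finite relation algebras in
general, and left the case of algebras with a normal representation open. By
Corollary~\ref{cor:reducts} this case is decidable, and if any Datalog program
works, then one of width $(4,6)$ does. \qed
\end{example}

\begin{corollary}\label{cor:pcsp}
Let $\Gamma\to\Delta$ be finite. Then $\Pcsp(\Gamma,\Delta)$ has bounded width
if and only if $(\Gamma,\Delta)$ has relational width $(2,3)$, and this is
decidable from $\Gamma$ and $\Delta$. In this case, a homomorphism $A\to\Delta$
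can be computed in polynomial time for every input $A$ with $A\to\Gamma$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with trivial groups and $r=m=1$. The test network
is computable. For the last statement, fix an orbit solution of it. Given $A$,
compute a $(2,3)$-system by the minimality algorithm, and form the network from
the proof of Theorem~\ref{thm:main}. Map this network to the test network as in
the proof of Proposition~\ref{prop:test}, which takes a transitive closure and a
topological sort. The resulting orbit assignment is a homomorphism to $\Delta$.
\qed
\end{proof}

For $\Gamma=\Delta$, the collapse in Corollary~\ref{cor:pcsp} is Barto's
theorem~\cite{Barto}, which was not used in our proof.

\subsection{Optimality}
Examples of the following kind are known; compare~\cite{MNPW}. We include the
short argument.

\begin{proposition}
For $r\geq2$ and $b\geq3$, none of the three numbers in the bound
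$(2r,\max(3r,b))$ can be lowered.
\end{proposition}

\begin{proof}
Let $B$ be the homogeneous structure with one $r$-ary relation $E$ and no
bounds. Let $\Gamma$ have the single relation $X(\bar x,\bar y)$, which states
that exactly one of $E(\bar x)$ and $E(\bar y)$ holds. An instance maps to
$\Gamma$ if and only if the graph that $X$ defines on its $r$-tuples is
bipartite. So the program from the introduction solves $\Csp(\Gamma)$.

Given $l\leq k$, let $A$ be an odd cycle of more than $\max(k,2)$ disjoint
blocks, each an $r$-tuple of distinct elements. Then $A\not\to\Gamma$. Let each
list consist of all injective partial homomorphisms with the appropriate domain.
The blocks contained in such a domain form a union of paths. An injective
partial homomorphism on a subset therefore extends to the domain, provided that
the subset contains at most one of these blocks or all of them. If $l<2r$ or
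$k<3r$, this applies to all subsets with at most $l$ elements. In both cases $A$
has an $(l,k)$-system.

For the number $b$, take the universal homogeneous $K_b$-free graph. Its CSP is
solved by a program that looks for a homomorphic image of $K_b$ in the symmetric
closure of the input. The instance $K_b$ is unsatisfiable. By homogeneity, its
partial homomorphisms form an $(l,k)$-system whenever $l\leq k<b$. \qed
\end{proof}

\subsection{Discussion}
The algorithm of Corollary~\ref{cor:reducts} assumes that the given bounds
describe a homogeneous structure, and does not check this. The test network is
very large, and we have not determined the complexity of the decision problem.
For arbitrary $\omega$-categorical templates, Corollary~\ref{cor:all} is a
characterization and not an algorithm, since locality refers to all instances.
Finally, the instances built in Section~\ref{sect:amplify} grow quickly with the
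number of pebbles. Our proof therefore does not show that a template outside
Datalog requires a number of pebbles that is linear in the size of the instance.

\end{document}
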